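\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newcommand{\N}{{\mathbb{N}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\Ch}{{\mathcal C}}
\newcommand{\Fh}{{\mathcal F}}
\newcommand{\Hh}{{\mathcal H}}
\newcommand{\Zh}{{\mathcal Z}}
\newcommand{\dr}{\mathrm{dr}\,}
\newcommand{\hr}{\mathrm{hr}\,}
\newcommand{\cdim}{\mathrm{cdim}\,}
\newcommand{\dimnuc}{\dim_{\mathrm{nuc}}}
\newcommand{\her}{\mathrm{her}}
\newcommand{\Prim}{\mathrm{Prim}}
\newcommand{\pp}[1]{\par\bigskip\noindent{\bf #1}\ }
\newenvironment{stat}[1]{{\bf #1:}\ \it}{\par}
\newenvironment{proof}{\par\medskip\noindent{\bf Proof:}}{\mbox{}\hfill$\Box$\par}

\begin{document}

\title{{\Large\sc Decomposition Rank and\\ Commutative Subquotients}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
We compute the decomposition rank of a separable $C^*$-algebra whenever it is finite. Unless the algebra is $AF$, it is the larger of $1$ and the maximal covering dimension of a space $X$ for which $\Ch_0(X)$ is a hereditary subalgebra of a quotient.\\
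It follows that the decomposition rank is subadditive on tensor products and that, when finite, it equals the nuclear dimension. For the $C^*$-algebra of a finitely generated nilpotent group, both invariants are given by the rank of the abelianized group.
\end{abstract}

\section{\large\sc Introduction}

The completely positive and the homogeneous rank of \cite{Wi1} and \cite{Wi2} measure the dimension of a nuclear $C^*$-algebra by treating completely positive approximations like open coverings. They led to the two invariants in use today, the decomposition rank of \cite{KW} and the nuclear dimension of \cite{WZ2}. A great deal is known about when these are finite, but their exact values have been found only for special classes of algebras. In this paper we determine the decomposition rank in all cases in which it is finite. The terms are fixed by the following

\pp{0.1}
\begin{stat}{Definition}
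Let $A$ be a separable $C^*$-algebra.\\
a) A c.p.\ map has order zero if it preserves orthogonality of positive elements. A c.p.\ map on a finite-dimensional $C^*$-algebra $F$ is $n$-decomposable if $F$ is a direct sum of $n+1$ ideals on each of which the map has order zero.\\
b) The decomposition rank $\dr A$ is the least $n$ such that the identity of $A$ is a pointwise limit of maps $\varphi\circ\psi$, where $\psi:A\to F$ and $\varphi:F\to A$ are c.p.c., $F$ is finite-dimensional and $\varphi$ is $n$-decomposable. If $\varphi$ is asked to be contractive only on each of the $n+1$ ideals, one obtains the nuclear dimension $\dimnuc A$.\\
c) We write $\cdim A$ for the supremum of $\dim X$ over all $X$ such that $\Ch_0(X)$ is a hereditary subalgebra of a quotient of $A$. Here $\dim\emptyset=-1$.
\end{stat}

\medskip
Nuclear dimension passes to quotients and hereditary subalgebras and generalizes covering dimension (\cite{WZ2}, Section 2), so
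\[
\cdim A\le\dimnuc A\le\dr A .
\]
Moreover, $\dimnuc A$ and $\dr A$ vanish precisely if $A$ is $AF$. Our main result says that there are no further obstructions.

\pp{0.2}
\begin{stat}{Theorem}
Let $A$ be a separable $C^*$-algebra of finite decomposition rank which is not $AF$. Then
\[
\dr A=\dimnuc A=\max\{1,\cdim A\}.
\]
\end{stat}

In \cite{Wi2}, 3.1.4, Winter proved a multiplicative estimate for the homogeneous rank of a tensor product and raised the problem of an additive one. The multiplicative estimate was carried over to the decomposition rank in \cite{KW}. From Theorem 0.2 we obtain, for all separable $A$ and $B$,
\[
\dr(A\otimes B)\le\dr A+\dr B .
\]
We also see that $\dr A\in\{0,1,\infty\}$ if $\cdim A\le1$, for instance if $A$ has real rank zero. This is the decomposition rank version of \cite{STW}, Problem LXXXI. The maximum formula for extensions (\cite{STW}, Problem LXXXII) follows for algebras of finite decomposition rank. Finally, for a finitely generated nilpotent group we replace the bound of \cite{EGM}, which is factorial in the Hirsch length, by the exact value.

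Earlier results concern two opposite situations. On the type I side, continuous trace algebras were treated in \cite{Wi2} and \cite{KW}, and subhomogeneous algebras in \cite{Wi3}. On the other side are algebras without elementary subquotients, i.e.\ with $\cdim A=-1$. For simple ones Theorem 0.2 is contained in \cite{CETWW} and \cite{CE}, and for $\mathcal O_\infty$-stable ones in \cite{BGSW}. The bound $\dr A\le2$ for $\Zh$-stable locally subhomogeneous algebras is proved in \cite{TW} and \cite{ENST}. The strongest result of this kind is the recent theorem of \cite{OA} that finite nuclear dimension and $\cdim A=-1$ imply $\dimnuc A\le1$. When both kinds of subquotients occur, exact values were available for particular classes of extensions, cf.\ \cite{EFS} and the references there. In general the two kinds are not separated by any composition series, and this is the main difficulty here. Our proof makes no use of $\Zh$-stability or classification.

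In Section 1 we describe a single colour by a positive element of a central sequence algebra, which we call flat. A flat element can be merged with a much finer one. As a consequence, $\dr A\le d$ holds as soon as there are $d+1$ flat elements with \emph{invertible} sum. In Section 2 we use $\cdim A\le d$ to find $d+1$ flat elements whose sum is nonzero at every character of the central sequence algebra. In Section 3 we enlarge these so that every colour is present wherever the sum fails to be invertible. What remains of the common kernel is then removed by rotating one colour against another. Section 4 contains the applications.

The merging procedure needs the approximations of the decomposition rank. We do not know whether the formula for $\dimnuc A$ persists if only the nuclear dimension is assumed to be finite.

\section{\large\sc Charts and flat elements}

Up to the end of 3.3.1, $A$ denotes a separable unital nuclear $C^*$-algebra.

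\subsection{\sc Flat elements}

\pp{1.1.1}
We write $\her(h)$ for the hereditary subalgebra generated by a positive element $h$, $\precsim$ for Cuntz subequivalence and $x^{\oplus M}$ for the direct sum of $M$ copies of $x$. For $\alpha<\beta$ let $g_{\alpha,\beta}$ be the continuous function on $\R$ which is $0$ up to $\alpha$, $1$ from $\beta$ on, and linear in between.

All ultrafilters are free and live on countable sets; $\omega$ is a fixed one on $\N$. Let $A_U$ be the ultrapower along $U$ and $\Fh_U:=A_U\cap A'$ the central sequence algebra (cf.\ \cite{Ki}). The product $U\times V$ is defined by $\lim_{U\times V}=\lim_{i\to U}\lim_{j\to V}$. Both $A_U$ and $A_V$ sit in $A_{U\times V}$, as the families which depend on one index only, and
\[
\Fh_V\mbox{ commutes with }A_U .
\]
We call the factors of a product $U_1\times\ldots\times U_N$ \emph{levels}; a level is \emph{finer} than those to its left. For $x\in\Fh_U$ we write $x^{(m)}$ for its copy on the $m$-th level of $U^N$. These copies define a unital $*$-homomorphism from the $N$-th maximal tensor power of $\Fh_U$ to $\Fh_{U^N}$.

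\pp{1.1.2}
We need three facts on c.p.\ order zero maps $\varphi:F\to B$ with $F$ unital.
\begin{itemize}
\item[(O1)] $\varphi=h\pi(\,.\,)$, where $h=\varphi(1)$ and $\pi:F\to B^{**}$ is a $*$-homomorphism which commutes with $h$ and sends $1$ to the support projection of $h$. For continuous $f\ge0$ with $f(0)=0$, $f(\varphi):=f(h)\pi(\,.\,)$ is an order zero map into $B$ (\cite{WZ1}). We call $h$ the \emph{height} of $\varphi$.
\item[(O2)] If $F$ is finite-dimensional, $\varphi$ lifts along any surjection onto $B$ to an order zero map of the same norm (\cite{Wi2}, 1.2.4, and \cite{KW}, 2.4).
\item[(O3)] If $F$ is finite-dimensional, $\varphi$ is contractive and $e\in B$ is a positive contraction with $\|h-he\|<\delta<\frac1{16}$, then there is a c.p.c.\ order zero map $F\to\her(e)$ which differs from $\varphi$ by less than $8\delta^{1/2}$ on positive contractions (\cite{KW}, Lemma 3.8).
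\end{itemize}

\pp{1.1.3}
A bounded family of c.p.\ order zero maps $\varphi_i:F_i\to A$ with finite-dimensional $F_i$ induces an order zero map $\varphi:E:=\prod_UF_i\to A_U$. We call such maps \emph{internal}, and use the same word if the target is another ultraproduct. Note that $f(\varphi)$ is induced by the $f(\varphi_i)$. With $h$ and $\pi$ as in (O1), set
\[
N_\varphi:=\{x\in A_U\mid xh=hx\in\varphi(E)\}=\{x\in A_U\mid x\pi(1)=\pi(1)x\in\pi(E)\}.
\]
This is a unital $C^*$-algebra, and $x\pi(1)=\pi(\hat x)$ defines a $*$-homomorphism
\[
N_\varphi\to E/\ker\varphi,\qquad x\mapsto\hat x .
\]

\noindent
\begin{stat}{Definition}
A chart is an internal order zero map $\varphi:E\to A_U$ with $A\subset N_\varphi$. An element of $A_U$ is flat if it is the height of a chart.
\end{stat}

\medskip
Flat elements are positive and lie in $\Fh_U$. They correspond to functions supported on a disjoint union of small open sets.

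\pp{1.1.4}
For $b\in A_+$ and a finite set $G\subset A$ of selfadjoint contractions define
\[
\delta_G(b):=\inf_\varphi\Big(\|b-\varphi(1)\|+\max_{a\in G}\min_{\|y\|\le1}\|ab-\varphi(y)\|\Big),
\]
where $\varphi$ runs through the c.p.\ order zero maps from finite-dimensional algebras to $A$. The function $\delta_G$ is $2$-Lipschitz.

\medskip\noindent
\begin{stat}{Lemma}
Let $h\in A_U$ be represented by positive elements $h_i$. Then $h$ is flat iff $\lim_U\delta_G(h_i)=0$ for all $G$.
\end{stat}

\begin{proof}
If $h$ is flat, lift the contractions $\hat a$, $a\in G$, to contractions in $\prod F_i$. Conversely, suppose the limits vanish. A diagonal argument yields maps $\varphi_i$ for which $\|h_i-\varphi_i(1)\|$ and $\min_{\|y\|\le1}\|ah_i-\varphi_i(y)\|$ tend to $0$ along $U$, for a dense set of selfadjoint contractions $a$ and hence for all of them. Then $ah\in\varphi(E)$ commutes with $h$. So $ah^2=hah$ is selfadjoint, and $a$ commutes with $h$.
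\end{proof}

\pp{1.1.5}
\begin{stat}{Proposition}
(i) The flat elements form a closed subset of $\Fh_U$. If $h$ is flat, then so are $f(h)$, for $f$ as in (O1), and $uhu^*$, for unitary $u\in\Fh_U$.\\
(ii) A sum of two orthogonal flat elements is flat.
\end{stat}

\begin{proof}
(i) The first claim follows from 1.1.4. For the others use the charts $f(\varphi)$ and $u\varphi(\,.\,)u^*$.

(ii) Let $h\perp k$ be heights of charts $(\varphi_i)$ and $(\varphi_i')$, which we may assume to be contractive. Lift $h$ and $k$ to orthogonal positive contractions $h_i$ and $k_i$. Since $\|h-h^{1+1/m}\|<1/m$, (O3) with $e=h_i^{1/m}$ moves $\varphi_i$ into $\her(h_i)$, for large $m$ and $U$-almost all $i$. The error is $O(m^{-1/2})$, independently of $F_i$. Do the same for $\varphi_i'$. The sum of the two new maps has order zero, so $\lim_U\delta_G(h_i+k_i)=O(m^{-1/2})$.
\end{proof}

\pp{1.1.6}
The \emph{multiplicity algebra} of a chart $\varphi=h\pi(\,.\,):E\to A_U$ is the $C^*$-algebra
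\[
B_\varphi:=\her(h)\cap\pi(E)'=\{x\in\her(h)\mid\varphi(y)xh=hx\varphi(y)\ \forall y\in E\}.
\]
The last condition says that certain norms tend to zero uniformly on the unit balls of the $F_i$. So if further levels are added, on either side, a chart remains a chart, and elements of $N_\varphi$ or $B_\varphi$ remain in these algebras. If $r$ belongs to the central sequence algebra of finer levels, then $f(h)r\in B_\varphi$ for all $f$ as in (O1).

\medskip\noindent
\begin{stat}{Lemma}
Every positive element of $B_\varphi$ is flat. In particular, $B_\varphi\subset\Fh_U$.
\end{stat}

\begin{proof}
By 1.1.5(i) it suffices to treat $x'=g(h)xg(h)$, where $x\in B_\varphi$ is positive and $g=g_{0,\eta}$. Write $\varphi_i=h_i\pi_i(\,.\,)$, lift $x$ to positive elements $x_i$ and set $x_i':=g(h_i)x_ig(h_i)$. For any choice of unitaries $u_i\in F_i$, the elements
\[
\pi_i(u_i)x_i'\pi_i(u_i)^*=g(\varphi_i)(u_i)\,x_i\,g(\varphi_i)(u_i)^*\in\her(h_i)
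\]
represent $\pi(u)x'\pi(u)^*=x'$. Hence their averages $\bar x_i$ over the unitary groups of the $F_i$ represent $x'$ as well. The maps $\pi_i(\,.\,)\bar x_i:F_i\to A$ have order zero and induce $\pi(\,.\,)x'$. This is a chart, since $ax'=\pi(\hat a)x'=x'a$ for $a\in A$.
\end{proof}

\subsection{\sc Refinements}

\pp{1.2.1}
Let $\varphi:E\to A_U$ and $\varphi':E'\to A_U$ be charts with heights $h$ and $k$. We say that $\varphi'$ \emph{refines} $\varphi$ if there is an internal order zero map $\theta:E\to E'$ with $\varphi(y)k=\varphi'(\theta(y))$ for all $y\in E$. In this case $\varphi(E)\subset N_{\varphi'}$.

\medskip\noindent
\begin{stat}{Lemma}
Let $\varphi'$ be a chart in $A_V$, regarded as a chart in $A_{U\times V}$. Then $A_U\subset N_{\varphi'}$, and $\varphi'$ refines every chart in $A_U$.
\end{stat}

\begin{proof}
By 1.1.3, $\varphi'=(\varphi'_j)$ defines a $*$-homomorphism from $A$ to a quotient of $\prod_jF_j'$. For the first claim, lift the images of the coordinates of $x\in A_U$ without increasing norms. For the second, compose each $\varphi_i$ with this $*$-homomorphism and lift by (O2) to order zero maps $\theta_{ij}:F_i\to F_j'$. For fixed $i$, $\varphi_i(y)\varphi_j'(1)-\varphi_j'(\theta_{ij}(y))$ tends to $0$ along $V$. This is uniform on the unit ball of $F_i$, because $F_i$ is finite-dimensional.
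\end{proof}

\pp{1.2.2}
Given $\eta>0$, we may discard all matrix summands of the $F_i'$ on which $\varphi_i'$ has norm less than $\eta$. The resulting chart is injective and refines every chart which $\varphi'$ refines, and $N_{\varphi'}$ can only grow. The height $k$ changes by at most $\eta$, and $f(k)$ does not change if $f$ vanishes on $[0,\eta]$.

So suppose that $\varphi'=k\pi'(\,.\,)$ is injective and refines $\varphi$. Then $x\mapsto\hat x$ maps $N_{\varphi'}$ to $E'$, and it sends $\varphi(y)$ to $\theta(y)$. Let $\rho_i:F_i\to F_i'$ be the $*$-homomorphism belonging to $\theta_i$, and let $C_i$ be the commutant of $\rho_i(F_i)$ in $\rho_i(1)F_i'\rho_i(1)$. Averaging over unitary groups shows that $C:=\prod_UC_i$ is the commutant of $\rho(E)$ in $\rho(1)E'\rho(1)$. Therefore
\[
B_\theta:=\overline{\hat hC\hat h}=\{z\in\her(\hat h)\mid\theta(y)z\hat h=\hat hz\theta(y)\ \forall y\in E\}.
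\]
We have $x\,f(\varphi')(z)\,x'=f(\varphi')(\hat xz\hat x')$ for $x,x'\in N_{\varphi'}$, $z\in E'$ and $f$ as in (O1). Comparing the descriptions of $B_\varphi$ and $B_\theta$, we obtain
\begin{equation}\label{transfer}
\hat x\in B_\theta\ \mbox{ for }x\in B_\varphi\cap N_{\varphi'},\qquad f(\varphi')(B_\theta)\subset B_\varphi .
\end{equation}

The advantage of $B_\theta$ is that it has many projections. Let $z\in B_\theta$ be positive and $\lambda>0$. Lift $z$ to positive elements of the $C_i$ and take their spectral projections for $[\lambda,\infty)$. We obtain a projection $p\in C$ which commutes with $z$ and satisfies
\[
zp\ge\lambda p,\qquad z(1-p)\le\lambda(1-p).
\]
In particular $p\in\her(z)\cap B_\theta$. We call $p$ a \emph{cut} of $z$ at $\lambda$.

\pp{1.2.3}
The next lemma is a noncommutative form of the saturated unions of \cite{BD}: those fine pieces which meet a coarse piece are absorbed by it, and the others are kept. Related ways of cutting one approximation to fit another appear in \cite{Wi3} and \cite{BW}.

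\medskip\noindent
\begin{stat}{Lemma}
Let $\varphi'$ be a chart with height $k$ which refines the charts $\varphi_1,\ldots,\varphi_r$. Let $x_l\in B_{\varphi_l}\cap N_{\varphi'}$ be pairwise orthogonal positive elements, and let $w_l\in B_{\varphi_l}\cap\her(x_l)$ be positive. Then $k+\sum_lw_l$ is flat.
\end{stat}

\begin{proof}
By 1.1.5(i) we may assume that $\varphi'$ is injective and, replacing $w_l$ by $g_{\lambda,2\lambda}(x_l)w_lg_{\lambda,2\lambda}(x_l)$, that $w_l\in\her((x_l-\lambda)_+)$ for some $\lambda>0$. By (\ref{transfer}) we can form a cut $p_l$ of $\hat x_l$ at $\lambda$, with respect to $\varphi_l$. The $p_l$ are pairwise orthogonal; let $p$ be their sum. We have $\varphi'(p_l)\in B_{\varphi_l}\cap\her(x_l)$ and
\[
\varphi'(1-p)(x_l-\lambda)_+=\varphi'((1-p)(\hat x_l-\lambda)_+)=0 .
\]
So the $r+1$ summands in
\[
k+\sum_lw_l=\varphi'(1-p)+\sum_l(\varphi'(p_l)+w_l)
\]
are pairwise orthogonal. The last $r$ of them are flat by 1.1.6. The same lemma shows that $\varphi'(p)$ commutes with $A$. As $\varphi'$ is injective, $p$ commutes with $\hat a$ for all $a\in A$. The restriction of $\varphi'$ to $(1-p)E'(1-p)$ is therefore a chart, and the first summand is flat, too. Now apply 1.1.5(ii).
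\end{proof}

\pp{1.2.4}
\begin{stat}{Corollary}
Let $h\in\Fh_U$ and $k\in\Fh_V$ be flat, and let $r\in\Fh_V$ be positive. Then $k+rh\in\Fh_{U\times V}$ is flat. In particular, a sum of flat elements from distinct levels is flat.
\end{stat}

\begin{proof}
Use 1.2.1, and 1.2.3 with $x_1=h$ and $w_1=rh$.
\end{proof}

\subsection{\sc Coverings and comparison}

\pp{1.3.1}
We can now pass from coverings to partitions of unity at no cost in colours.

\medskip\noindent
\begin{stat}{Theorem}
The following are equivalent:\\
(i) $\dr A\le d$.\\
(ii) The unit of $A_\omega$ is a sum of $d+1$ flat elements.\\
(iii) Some $A_U$ contains $d+1$ flat elements with invertible sum.
\end{stat}

\begin{proof}
(i) $\Rightarrow$ (ii): A sequence of $d$-decomposable approximations induces c.p.c.\ maps $\Psi:A\to E=E_0\oplus\ldots\oplus E_d$ and $\Phi:E\to A_\omega$ with $\Phi\Psi(a)=a$. As in \cite{KW}, the Schwarz inequality shows that $\Psi(A)$ lies in the multiplicative domain of $\Phi$. Thus
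\begin{equation}\label{module}
a\Phi(y)=\Phi(\Psi(a)y),\qquad\Phi(y)a=\Phi(y\Psi(a))\qquad\forall a\in A,\ y\in E ;
\end{equation}
this does not use the unit of $A$. So the restrictions of $\Phi$ to the $E_j$ are charts. Their heights add up to $\Phi(1)=\Phi(\Psi(1))=1$.

(ii) $\Rightarrow$ (iii) is trivial.

(iii) $\Rightarrow$ (i): After scaling we have flat $k_0,\ldots,k_d$ with $\eta\le W:=\sum k_j\le1$ for some $\eta>0$. Define $w_{j,N}\in\Fh_{U^N}$ by $w_{j,1}:=k_j$ and
\[
w_{j,N+1}:=k_j^{(N+1)}+(1-W^{(N+1)})\,w_{j,N}.
\]
These elements are flat by 1.2.4, and $1-\sum_jw_{j,N}=\prod_{m=1}^N(1-W^{(m)})$. Given $\varepsilon>0$, fix $N$ with $(1-\eta)^N<\varepsilon$, so that $1-\varepsilon\le\sum_jw_{j,N}\le1$. Let $\varphi_j=(\varphi_{j,i})_i$ be a chart with height $w_{j,N}$. By the Choi--Effros theorem the associated map $a\mapsto\hat a$ lifts to c.p.c.\ maps $\psi_{j,i}:A\to F_{j,i}$, and $(\varphi_{j,i}\psi_{j,i}(a))_i$ represents $aw_{j,N}$. For a given finite set of contractions and $U^N$-almost all $i$,
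\[
\Big(\bigoplus_jF_{j,i},\ \bigoplus_j\psi_{j,i},\ \frac1{1+\varepsilon}\sum_j\varphi_{j,i}\Big)
\]
is then a $d$-decomposable c.p.c.\ approximation within $3\varepsilon$.
\end{proof}

\pp{1.3.2}
Comparison in central sequence algebras was derived from finite nuclear dimension in \cite{RT}. The version we need has a short proof in the present language.

\medskip\noindent
\begin{stat}{Lemma}
Let $\dr A\le n$, $M\in\N$ and $L=M(n+1)^2$. Suppose that $x,y_1,\ldots,y_L\in\Fh_U$ are positive, that the $y_l$ are pairwise orthogonal and that $x\precsim y_l^{\oplus M}$ over $\Fh_U$ for each $l$. Then $x\precsim\sum_ly_l$ in $\Fh_{\omega\times U\times\omega}$.
\end{stat}

\begin{proof}
Write $1=\sum_{s=0}^nh_s$ on the first level and $1=\sum_{t=0}^nk_t$ on the third, with flat summands. Then $x=\sum_{s,t}xh_sk_t$. Group the $y_l$ into $(n+1)^2$ sums of $M$ terms. Each such sum $y$ satisfies $x^{\oplus M}\precsim y^{\oplus M}$, and it suffices to show $xhk\precsim y$ for $h=h_s$ and $k=k_t$.

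Let $\varphi$ and $\varphi'$ be charts with heights $h$ and $k$. The elements below $y$ form a closed set, so we may assume that $\varphi'$ is injective. By 1.1.6 and 1.2.1, $f\otimes z\mapsto f(h)z$ is a $*$-homomorphism from $\Ch_0((0,1])\otimes\Fh_U$ to $B_\varphi\cap N_{\varphi'}$. Hence the images $X,Y\in B_\theta$ of $xh$ and $yh$ satisfy $X^{\oplus M}\precsim Y^{\oplus M}$ over $C$. Given $\varepsilon>0$, there is then $\delta>0$ such that, for almost all $i$, the rank of $(X_i-\varepsilon)_+$ is at most that of $(Y_i-\delta)_+$ in every summand of $C_i$. So there is $v\in C$ with $v^*v=(X-\varepsilon)_+$ and $g_{0,\delta}(Y)v=v$; in particular $v\in B_\theta$. By (\ref{transfer}) and 1.1.6, $w:=(\varphi')^{1/2}(v)$ commutes with $A$. It satisfies $w^*w=(xh-\varepsilon)_+k$ and $ww^*\in\her(y)$. Now let $\varepsilon\to0$.
\end{proof}

\section{\large\sc Characters of the central sequence algebra}

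In this section and up to the end of 3.3.1 we assume that $\dr A\le n<\infty$ and $\cdim A\le d$, where $d\ge0$. We show that $d+1$ flat elements suffice to cover the characters of $\Fh_\omega$. The first step follows the proof of \cite{Wi2}, Theorem 4.2.1.

\pp{2.1}
\begin{stat}{Lemma}
Let $I\lhd A$ be an ideal and let $u\in A$ be a positive contraction. Suppose the image of $u$ lies in the ideal $L\lhd A/I$ generated by a commutative hereditary subalgebra $\Ch_0(X)$. Then there are flat contractions $k_0,\ldots,k_d\in A_\omega$ such that $(1-\sum_jk_j)u$ vanishes in $(A/I)_\omega$.
\end{stat}

\begin{proof}
$L$ is a continuous trace algebra with spectrum $X$, and $\dim X\le d$. For $t\in X$ let $\sigma_t$ be the corresponding irreducible representation of $A/I$ on $\Hh_t$. Then $\sigma_t(L)$ is the algebra of compact operators, and $t\mapsto\|\sigma_t(x)\|$ lies in $\Ch_0(X)$ for $x\in L$ (\cite{RW}, Chapter 5).

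Fix a finite set $G\subset A$ of selfadjoint contractions and $\varepsilon>0$. Every representation of an algebra of finite decomposition rank is quasidiagonal (\cite{KW}, Section 5). So there is a finite rank projection $P_t$ on $\Hh_t$ which commutes with $\sigma_t(G)$ within $\varepsilon$ and satisfies $\|(1-P_t)\sigma_t(u)\|<\varepsilon$. By (O2), the inclusion of $P_t\sigma_t(L)P_t$ lifts to a c.p.c.\ order zero map $\varphi_t$ into $L$. The elements
\[
a\varphi_t(1)-\varphi_t(P_t\sigma_t(a)P_t)\quad(a\in G)\qquad\mbox{and}\qquad(1-\varphi_t(1))u
\]
of $L$ have norm less than $\varepsilon$ at $t$, hence on an open neighborhood $O_t$ of $t$.

The set $K:=\{t\mid\|\sigma_t(u)\|\ge\varepsilon\}$ is compact. Cover $X$ by $X\setminus K$ and finitely many $O_t$. This covering has a finite open refinement consisting of $d+1$ families of pairwise disjoint sets (\cite{KW}, Proposition 1.6). From a subordinate partition of unity keep those functions $e_\alpha$ whose open set lies in some $O_{t(\alpha)}$; they add up to $1$ on $K$. Summing the maps $e_\alpha\cdot\varphi_{t(\alpha)}$ over the $j$-th family, we obtain a c.p.c.\ order zero map $\varphi_j:F_j\to L$. By construction,
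\begin{equation}\label{local}
\min_{\|y\|\le1}\|a\varphi_j(1)-\varphi_j(y)\|\le\varepsilon\quad(a\in G),\qquad\Big\|\Big(1-\sum_j\varphi_j(1)\Big)u\Big\|\le\varepsilon
\end{equation}
in $A/I$.

Lift $\varphi_j$ to a c.p.c.\ order zero map $\tilde\varphi_j:F_j\to A$. A quasicentral approximate unit of $I$ defines $e\in\Fh_\omega$ with $\|(1-e)x\|=\|x+I\|$ for $x\in A$. The order zero maps $(1-e)\tilde\varphi_j$ satisfy the first estimate of (\ref{local}) in $A_\omega$ and the second in $(A/I)_\omega$. Lifting once more and choosing a coordinate, we find positive contractions $k_j\in A$ with $\delta_G(k_j)<2\varepsilon$ and $\|(1-\sum k_j)u+I\|<2\varepsilon$. Now let $G$ increase to a dense set, let $\varepsilon\to0$ and apply 1.1.4.
\end{proof}

\pp{2.2}
Away from the commutative subquotients, characters are excluded by a bounded number of elements with square zero; compare \cite{WZ2}, Proposition 4.3.

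\medskip\noindent
\begin{stat}{Lemma}
Let $J$ be a separable $C^*$-algebra without characters and with $\dr J\le n$. For every positive contraction $e\in J$ and $\varepsilon>0$ there are contractions $x_1,\ldots,x_{2n+2}\in J$ with $x_m^2=0$ and $e\le\sum_m(x_m^*x_m+x_mx_m^*)+\varepsilon$.
\end{stat}

\begin{proof}
Take $\Psi:J\to E=E_0\oplus\ldots\oplus E_n$ and $\Phi:E\to J_\omega$ as in (\ref{module}). Let $z\in E$ be the central projection given by those one-dimensional summands on which the maps inducing $\Phi$ have norm at least $\varepsilon/(2n+2)$. Let $z'$ be given by the other one-dimensional summands; then $\|\Phi(z')\|\le\varepsilon/2$. Since $\Phi$ is injective on each $zE_l$, (\ref{module}) shows that $z\Psi(\,.\,)$ is a $*$-homomorphism. Its range is commutative, so it is zero. Hence
\[
e=\Phi\Psi(e)\le\Phi(1-z-z')+\varepsilon/2 .
\]
For $r\ge2$, $M_r$ contains two contractions $y_1,y_2$ with square zero and $\sum(y_m^*y_m+y_my_m^*)\ge1$. So the same holds for each $(1-z-z')E_l$, coordinatewise. Apply $(\Phi|_{E_l})^{1/2}$ to these elements and choose a suitable coordinate.
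\end{proof}

\pp{2.3}
\begin{stat}{Proposition}
There are flat elements $k_0,\ldots,k_d\in\Fh_\omega$ such that no character of $\Fh_\omega$ vanishes on all of them.
\end{stat}

\begin{proof}
Set $\eta:=1/(n+2)$. Given a finite set $G$ of selfadjoint contractions and $\varepsilon>0$, we shall find in $A$ positive contractions $h_0,\ldots,h_n,k_0,\ldots,k_d$ and contractions $x_{l,m}$, $0\le l\le n$, $1\le m\le2n+2$, with the following properties:
\begin{itemize}
\item[(a)] $\delta_G(h_l)$, $\delta_G(k_j)$ and $\|1-\sum_lh_l\|$ are less than $\varepsilon$;
\item[(b)] $x_{l,m}^2=0$ and $\|[x_{l,m},a]\|\le\varepsilon$ for $a\in G$;
\item[(c)] with $R:=(1-\sum_jk_j)_+$ we have
\[
(h_l-\eta)_+^{1/2}R\,(h_l-\eta)_+^{1/2}\le\sum_m(x_{l,m}^*x_{l,m}+x_{l,m}x_{l,m}^*)+4\varepsilon .
\]
\end{itemize}
This suffices. Indeed, letting $G$ increase and $\varepsilon\to0$, we obtain elements of $\Fh_\omega$ such that the $k_j$ are flat, $\sum h_l=1$, and (b) and (c) hold with $\varepsilon=0$. Any character $\chi$ annihilates the $x_{l,m}$. If it also annihilates the $k_j$, then (c) gives $\chi(h_l)\le\eta$ for all $l$, which contradicts $\sum h_l=1$.

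By 1.3.1(ii) there are c.p.c.\ order zero maps $\varphi_l=h_l\pi_l(\,.\,):F_l\to A$ with $\|1-\sum h_l\|<\varepsilon$, such that for each $a\in G$ some selfadjoint contraction $y\in F_l$ satisfies $\|(a-\pi_l(y))h_l\|<\varepsilon\eta/2$. Then every contraction in $\her((h_l-\eta)_+)$ which commutes with $\pi_l(F_l)$ commutes with $G$ within $\varepsilon$.

Let $b$ run through the matrix summands of all the $F_l$. For a summand $M_r\subset F_l$ with unit $1_b$ set
\[
u_b:=(\varphi_l(1_b)-\eta)_+,\qquad B_b:=\her((\varphi_l(e_{11})-\eta)_+).
\]
Then $\her(u_b)\cong M_r\otimes B_b$, with $\pi_l(M_r)$ acting on the first factor. The commutator ideal $J_b$ of $B_b$ has no characters, and $\dr J_b\le n$ because $J_b$ is hereditary in $A$. Let $I_b\lhd A$ be the ideal generated by $J_b$. Then $I_b\cap\her(u_b)=M_r\otimes J_b$, and the image of $B_b$ in $A/I_b$ is commutative. So 2.1 applies to $I_b$ and $u_b$ and yields flat contractions $k_j^b$.

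Place these on a separate level for each $b$, in some $A_U$, and put $k_j:=g_{0,1}(\sum_bk_j^b)$. This contraction is flat by 1.2.4. It dominates each $k_j^b$, since the summands commute. Thus $W:=\sum_jk_j$ satisfies $u_bWu_b\ge u_b^2$ in $(A/I_b)_U$. As $W$ commutes with $u_b$, the element $R=(1-W)_+$ satisfies $Ru_b=0$ there. In $A_U$ we also have $u_b^{1/2}Ru_{b'}^{1/2}=0$ for distinct summands $b,b'$ of the same $F_l$.

Now pass to a suitable coordinate, keeping the notation. We obtain $k_j\in A$ with $\delta_G(k_j)<\varepsilon$ such that $c_b:=u_b^{1/2}Ru_b^{1/2}$ has norm less than $\varepsilon$ modulo $I_b$, and such that the left hand side of (c) is within $\varepsilon$ of $\sum_{b\subset F_l}c_b$. Then $(c_b-\varepsilon)_+\in M_r\otimes J_b$. An approximate unit of $J_b$ provides a positive contraction $e_b\in J_b$ with $c_b\le1\otimes e_b+2\varepsilon$. Apply 2.2 to $e_b$ to obtain $x_{b,m}\in J_b$, and set
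\[
x_{l,m}:=\sum_{b\subset F_l}1\otimes x_{b,m}.
\]
For fixed $l$ the algebras $\her(u_b)$ are pairwise orthogonal, so (b) and (c) follow.
\end{proof}

\section{\large\sc Dimension reduction}

\subsection{\sc Averages in tensor powers}

\pp{3.1.1}
For a state $\tau$ we write $\|x\|_\tau:=\tau(x^*x)^{1/2}$. Suppose a $C^*$-algebra is generated by commuting unital subalgebras $D_1,\ldots,D_N$, and let $\sigma$ be a factor representation of it. Then the restrictions of $\sigma$ to the $D_m$ are factorial. The algebraic tensor product of the $\sigma(D_m)$ therefore embeds into the image of $\sigma$, and the operator norm dominates the spatial norm (\cite{Ta}, Section IV.4). So any product of states on the $\sigma(D_m)$ is a state on the image of $\sigma$.

\pp{3.1.2}
Answering a question from \cite{KR}, it was shown in \cite{OA} by a Gaussian argument that a unital $C^*$-algebra without characters has two full orthogonal positive elements in some tensor power. We need a statement of this kind which allows for characters and keeps track of given elements. We derive it from the law of large numbers and the strict convexity of the squared Euclidean norm.

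\medskip\noindent
\begin{stat}{Lemma}
Let $D$ be a unital $C^*$-algebra, $k_0,\ldots,k_d\in D_+$ and $\gamma>0$. Suppose that $\chi(\sum_jk_j)\ge3\gamma$ for every character $\chi$ of $D$. Then for every $\varepsilon>0$ there are $N\in\N$ and a positive contraction $z$ in the $N$-th maximal tensor power $D_N$ with the following property. Set $b_j:=\frac1N\sum_mk_j^{(m)}$. Each factor representation $\sigma$ of $D_N$ satisfies one of:
\begin{itemize}
\item[(a)] $\sigma(\sum_jb_j)\ge\gamma$.
\item[(b)] For every $j$ and every $\mu\in[0,1]$ there is a state $\tau$ on $\sigma(D_N)$ with $\|z-\mu\|_\tau<\varepsilon$ and $\|b_j-\beta\|_\tau<\varepsilon$, where $\beta=\|\sigma(b_j)\|$.
\end{itemize}
\end{stat}

\begin{proof}
We may assume that the $k_j$ are contractions and that $\varepsilon<1$. Put $K:=\sum k_j$. The element $(3\gamma-K)_+$ lies in the commutator ideal. So it is within $\gamma/2$ of a finite sum of terms $a[x_i,x_{i'}]a'$, where $x_1,\ldots,x_q$ are selfadjoint contractions. In any representation, $\|[x_i,x_{i'}]\|$ is at most the diameter of the spectrum of $x_i$. Hence there is $\delta>0$ such that, in every unital representation of $D$, either $K\ge2\gamma$ or the spectrum of some $x_i$ has diameter at least $\delta$.

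Set $\Lambda:=2\pi(16q/(\delta\varepsilon))^2$ and choose $N$ with $(2+\Lambda q)N^{-1/2}<\varepsilon$. Define
\[
S_i:=\frac1N\sum_mx_i^{(m)},\qquad T:=\sum_iS_i^2,\qquad z:=\frac{1+\cos(\Lambda T)}2 .
\]
For a product state $\tau$ let $s(\tau):=(\tau(S_1),\ldots,\tau(S_q))\in\R^q$. By independence, $\|S_i-\tau(S_i)\|_\tau$ and $\|b_j-\tau(b_j)\|_\tau$ are at most $N^{-1/2}$. It follows that $\|T-|s(\tau)|^2\|_\tau\le2qN^{-1/2}$, and so
\begin{equation}\label{lln}
\Big\|z-\frac{1+\cos(\Lambda|s(\tau)|^2)}2\Big\|_\tau\le\Lambda qN^{-1/2}<\varepsilon .
\end{equation}

Let $\sigma$ be a factor representation, with restrictions $\sigma_m$ to the factors, and suppose that (a) fails. Then $\sigma_m(K)\ge2\gamma$ holds for fewer than $N/2$ indices $m$. So there is one $i$ for which the spectrum of $\sigma_m(x_i)$ has diameter at least $\delta$ for at least $N/(2q)$ indices. By 3.1.1, $\sigma(D_N)$ has two product states whose vectors $s(\,.\,)$ are at least $\delta/(2q)$ apart.

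Given $j$, choose a product state $\tau^0=\bigotimes\tau_m^0$ on $\sigma(D_N)$ with $\tau_m^0(k_j)=\|\sigma_m(k_j)\|$. Then $\tau^0(b_j)=\beta$. There is another product state $\tau^1$ with $|s(\tau^1)-s(\tau^0)|\ge\delta/(4q)$. Put
\[
\tau^t:=\bigotimes_m((1-t)\tau_m^0+t\tau_m^1).
\]
Then $s(\tau^t)$ is affine in $t$, so $|s(\tau^t)|^2$ is a quadratic polynomial with leading coefficient at least $(\delta/(4q))^2$. Its values on $[0,\varepsilon/2]$ fill an interval of length at least $(\delta\varepsilon/(16q))^2=2\pi/\Lambda$. By (\ref{lln}) there is $t\in[0,\varepsilon/2]$ with $\|z-\mu\|_{\tau^t}<\varepsilon$. Finally, $\|b_j-\beta\|_{\tau^t}\le N^{-1/2}+t<\varepsilon$.
\end{proof}

\subsection{\sc Enlarging the colours}

\pp{3.2.1}
\begin{stat}{Proposition}
Some central sequence algebra $\Fh$ of $A$ contains flat elements $H_0,\ldots,H_d$ such that, for every $j$, the sum $H_0+\ldots+H_d$ is invertible modulo the ideal of $\Fh$ generated by $H_j$.
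\end{stat}

\begin{proof}
Let us first describe the idea. Under alternative (a) of 3.1.2, the $b_j$ already have invertible sum. Under alternative (b), orthogonal functions of $z$ can separate the $n+1$ colours of a flat partition of unity, and this yields a single flat element which does not vanish. But $z$ need not be compatible with a chart for $b_j$, so the two constructions cannot simply be added. We therefore take two copies of the data, and use a cut inside the finer chart to pass from one construction to the other.

\medskip
{\it Step 1: Construction.} Put $\gamma:=17(d+1)$. The character space of $D:=\Fh_\omega$ is compact, so after scaling the elements $k_j$ of 2.3 satisfy the hypothesis of 3.1.2. Fix pairwise orthogonal continuous functions $f_0,\ldots,f_n\ge0$ on $[0,1]$ and points $\mu_l$ with $f_l(0)=0$ and $f_l(\mu_l)=1$. Let $0<\varepsilon<1/5$. How small $\varepsilon$ has to be will depend only on the $f_l$ and the norms $\|k_j\|$.

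Take $N$, $z$ and $b_j$ from 3.1.2 and regard them in $\Fh_V$, where $V:=\omega^N$. The $b_j$ are flat by 1.2.4. We work in $\Fh:=\Fh_{\omega\times V\times V}$ and number the three factors $0,1,2$. On level $0$ write $1=h_0+\ldots+h_n$, where $h_l$ is the height of a chart $\varphi_l$. The copies of $b_j$ and $z$ on level $1$ are called $a_j$ and $y$; those on level $2$ keep their names.

Fix $j$ and write $a=a_j$, $b=b_j$. Let $\varphi$ be a chart on level $1$ with height $a$. Let $\varphi'$ arise from a chart on level $2$ with height $b$ by discarding the summands of norm less than $1$, as in 1.2.2. Working in $A_{V\times V}$, let $p$ be a cut of $\hat a$ at $5$, and define
\begin{eqnarray*}
P&:=&10\,g_{4,5}(\varphi')(p)\ =\ 10\,g_{4,5}(b)\,\pi'(p),\\
Z&:=&(1-g_{6,7}(b))\,z\,(1-g_{6,7}(b)),\\
c&:=&a+P+5(a-3)_+Z-8,\\
v&:=&1-g_{-3,0}(c),\\
y_l&:=&f_l(vyv).
\end{eqnarray*}
Finally, set
\[
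H_j:=(b-8)_++c_++\sum_{l=0}^ny_lh_l .
\]
The first three terms of $c$ are positive, so
\begin{equation}\label{dom}
H_j\ge a_j-8\qquad\mbox{and}\qquad H_j\ge b_j-8 .
\end{equation}
Since $p$ is a projection and a cut at $5$, we also have
\begin{eqnarray}
P\,g_{4,5}(a)&=&P,\label{P1}\\
P\,(a-5)_+&=&10\,g_{4,5}(b)\,(a-5)_+,\label{P2}\\
P\,(b-5)_+&=&5\,(P-8)_+(b-5)_+ .\label{P3}
\end{eqnarray}

\medskip
{\it Step 2: $H_j$ is flat.} By 1.1.6 and (\ref{transfer}), the first three terms of $c$ lie in $B_\varphi$. Hence $c_+\in B_\varphi$ and $c\in\Fh_{V\times V}$. So $y_l\in\Fh_{V\times V}$, and $y_lh_l\in B_{\varphi_l}$. The elements $c_+,y_0h_0,\ldots,y_nh_n$ are pairwise orthogonal, because $c_+v=0$ and the $f_l$ are orthogonal.

The chart $\varphi'':=(\varphi'-8)_+$ has height $k:=(b-8)_+$ and lives on the finest level. By 1.2.1 it refines $\varphi$ and the $\varphi_l$, and $N_{\varphi''}$ contains $a$, $y$ and the $h_l$. It also contains $Z$ and $P$, since $Zk=kZ=0$ and $Pk=kP=10\varphi''(p)$. So it contains $c_+$ and the $y_lh_l$. Lemma 1.2.3, with $w_l=x_l$, now shows that $H_j$ is flat.

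\medskip
{\it Step 3: A product state.} Let $Q$ be the quotient of $\Fh$ by the ideal generated by $H_j$, and suppose that $\sum_iH_i$ is not invertible in $Q$. From now on we compute in $Q$. There $y_lh_l=0$ for all $l$, and $c\le0$. The latter implies $P\le8$. Using (\ref{P3}) and then (\ref{P2}), we obtain
\begin{equation}\label{inQ}
a+5(a-3)_+Z\le8,\qquad P(b-5)_+=0,\qquad(a-5)_+(b-5)_+=0 .
\end{equation}
Let $R_0\subset Q$ be the $C^*$-algebra generated by the $h_l$, and let $R_1$ and $R_2$ be the images of $D_N$ on levels $1$ and $2$. These commute; let $R$ be the $C^*$-algebra they generate. Some state of $Q$ annihilates all $H_i$. By (\ref{dom}) its value on $\sum_i(a_i+b_i)$ is at most $16(d+1)$, and then the same is true for some pure state of $R$. Let $\sigma$ be the corresponding irreducible representation. Alternative (a) of 3.1.2 fails for its restrictions to $R_1$ and $R_2$, so both satisfy (b).

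Put $\beta:=\|\sigma(b)\|$. Choose any state $\tau_0$ on $\sigma(R_0)$ and an index $l$ with $\tau_0(h_l)>0$. Then choose states $\tau_1$ on $\sigma(R_1)$ and $\tau_2$ on $\sigma(R_2)$ with
\[
\|y-\mu_l\|_{\tau_1}<\varepsilon,\qquad\|z\|_{\tau_2}<\varepsilon,\qquad\|b-\beta\|_{\tau_2}<\varepsilon .
\]
By 3.1.1, $\tau_0\otimes\tau_1\otimes\tau_2$ is a state on $\sigma(R)$, hence on $R$. Extend it to $Q$, and let $\xi$ be the cyclic vector of the GNS representation of $Q$. Let $\Hh$ be the closed span of $R_0R_1\xi$. This space is invariant under $R_0$ and $R_1$, and
\[
\|x|_\Hh\|\le\|\sigma(x)\|\quad(x\in R_1),\qquad\|x|_\Hh\|=\|x\|_{\tau_2}\quad(x\in R_2).
\]

\medskip
{\it Step 4: We have $\|\sigma(a)\|\le5$ and $\|P|_\Hh\|\le10\varepsilon$.} Suppose first that $\beta\le6$. Then $\sigma(Z)=\sigma(z)$, and this has norm at least $1-\varepsilon$ by (b). Evaluating the inequality in (\ref{inQ}) in a product state which attains the norms of $\sigma(a)$ and $\sigma(z)$, we find
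\[
\|\sigma(a)\|+5(1-\varepsilon)(\|\sigma(a)\|-3)_+\le8 .
\]
So $\|\sigma(a)\|\le4$, and $P|_\Hh=0$ by (\ref{P1}).

Now suppose that $\beta>6$. Then $\sigma((b-5)_+)\ne0$, so $\sigma((a-5)_+)=0$ by (\ref{inQ}) and 3.1.1. On $\Hh$, the operator $(b-5)_+$ is within $\varepsilon$ of the scalar $\beta-5>1$. As $P(b-5)_+=0$ and $\|P\|\le10$, the claim follows.

\medskip
{\it Step 5: The contradiction.} The function $g_{6,7}$ is $1$-Lipschitz, so $\|Z|_\Hh\|\le2\varepsilon$. Together with Step 4 this gives
\[
\|(c-(a-8))|_\Hh\|\le30\varepsilon .
\]
The operator $a-8$ leaves $\Hh$ invariant, and its restriction has spectrum in $[-8,-3]$, where $1-g_{-3,0}$ equals $1$. The norms of $a$ and $c$ are bounded in terms of $\|k_j\|$. By induction, $\|(c^m-(a-8)^m)|_\Hh\|=O(\varepsilon)$ for each $m$. Polynomial approximation now yields $\|(v-1)|_\Hh\|\le\varepsilon'$, where $\varepsilon'$ depends only on $\varepsilon$ and $\|k_j\|$ and tends to $0$ with $\varepsilon$.

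The vector $\zeta:=h_l\xi\in\Hh$ is nonzero and satisfies $\|(y-\mu_l)\zeta\|\le\varepsilon\|\zeta\|$. Since $y\zeta\in\Hh$ as well,
\[
\|(vyv-\mu_l)\zeta\|\le(2\varepsilon'+\varepsilon)\|\zeta\| .
\]
But $f_l$ is strictly positive near $\mu_l$. So if $\varepsilon$ was chosen small enough, then $y_lh_l\xi=f_l(vyv)\zeta\ne0$. This contradicts $y_lh_l=0$ in $Q$.
\end{proof}

\subsection{\sc The main result}

\pp{3.3.1}
It remains to remove the common kernel. This step needs two colours.

\medskip\noindent
\begin{stat}{Theorem}
Let $A$ be separable and unital, with $\dr A\le n<\infty$ and $\cdim A\le d$. If $d\ge1$, then $\dr A\le d$.
\end{stat}

\begin{proof}
Take $H_0,\ldots,H_d\in\Fh$ from 3.2.1 and let $W$ be their sum. For some $\eta>0$, $(2\eta-W)_+$ lies in the ideal generated by $H_0$ and in the ideal generated by $H_1$. So there are $\lambda>0$ and $M\in\N$ such that $e_j:=(H_j-\lambda)_+$ satisfies $(\eta-W)_+\precsim e_j^{\oplus M}$ for $j=0,1$. Set
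\[
r:=(\lambda-H_0)_+(\eta-W)_+(\lambda-H_0)_+ .
\]
Then $re_0=0$, and $r\precsim e_j^{\oplus M}$ for $j=0,1$.

We make $r$ small by multiplying commuting copies, a device familiar from \cite{KR}. Put $L:=M^2(n+1)^2$, take $2L$ copies of $\Fh$ as levels and define
\[
x:=r^{(1)}\cdots r^{(2L)},\qquad y_l:=r^{(1)}\cdots r^{(2l-2)}e_0^{(2l-1)}e_1^{(2l)}\quad(l=1,\ldots,L).
\]
The elements $x,y_1,\ldots,y_L$ are pairwise orthogonal, and $x\precsim y_l^{\oplus M^2}$. By 1.3.2, after adding two more levels we have $x\precsim y:=\sum y_l$ in the central sequence algebra. Put $\kappa:=(\lambda^2\eta)^{2L}$. There is a contraction $v$ in the central sequence algebra such that $vv^*\in\her(y)$ and $v^*v$ is a strictly positive multiple of $(x-\kappa/2)_+$. Note that $v^2=0$.

The elements
\[
K_j:=g_{0,\lambda}\Big(\sum_{m=1}^{2L}H_j^{(m)}\Big),\qquad j=0,\ldots,d,
\]
are flat by 1.2.4. For $j=0,1$, $K_j$ acts as a unit on each $e_j^{(m)}$, hence on $y$. Thus $K_0v=K_1v=v$. Let $u:=\exp(v-v^*)$. By 1.1.5(i) and 1.3.1 it suffices to show that
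\[
uK_0u^*+K_1+\ldots+K_d
\]
is invertible.

If it is not, then in some representation a unit vector $\zeta$ is annihilated by all of the summands. Set $\xi:=u^*\zeta$. Then $v^*\xi=v^*K_0\xi=0$ and $v^*\zeta=v^*K_1\zeta=0$. From $v^2=0$ and $v^*\xi=0$ the exponential series gives
\[
\zeta=u\xi=(\cos|v|)\,\xi+v\,\frac{\sin|v|}{|v|}\,\xi .
\]
Applying $v^*$, we obtain $|v|(\sin|v|)\xi=0$. As $\|v\|\le1$, this means $v\xi=0$, and so $\zeta=\xi$. Therefore all $K_j$ annihilate $\xi$, and hence so do all $H_j^{(m)}$. But then $r^{(m)}\xi=\lambda^2\eta\,\xi$ for all $m$, so $x\xi=\kappa\xi$. This implies $v\xi\ne0$, a contradiction.
\end{proof}

\pp{3.3.2}
\begin{stat}{Lemma}
If $A$ is separable and $I\lhd A$, then $\cdim A\le\max\{\cdim I,\cdim A/I\}$.
\end{stat}

\begin{proof}
Let $\Ch_0(X)\subset A/J$ be hereditary. Its intersection with the image of $I$ is $\Ch_0(O)$ for an open set $O\subset X$, and this algebra is hereditary in a quotient of $I$. Moreover, $\Ch_0(X\setminus O)$ is hereditary in $A/(I+J)$. Since $O$ is $\sigma$-compact, the countable sum theorem (\cite{HW}, Theorem III.2) gives $\dim X\le\max\{\dim O,\dim(X\setminus O)\}$.
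\end{proof}

\pp{3.3.3}
{\bf Proof of Theorem 0.2:} Put $d:=\max\{1,\cdim A\}$. We saw in the introduction that $d\le\dimnuc A\le\dr A$. The unitization $\tilde A$ satisfies $\dr\tilde A=\dr A<\infty$ by \cite{KW}, Proposition 3.13, and $\cdim\tilde A\le d$ by 3.3.2. So $\dr A\le d$ by 3.3.1.\hfill$\Box$

\section{\large\sc Applications}

\subsection{\sc Tensor products and extensions}

\pp{4.1.1}
Let $A$ be separable. Call a subset of $\Prim\,A$ an \emph{abelian piece} if it is the spectrum of a commutative hereditary subalgebra of a quotient. Such a set is locally closed. Let $\Prim_eA$ be the set of kernels of those irreducible representations whose image contains the compact operators. It contains every abelian piece.

\medskip\noindent
\begin{stat}{Lemma}
(i) $\Prim_eA$ is a countable union of abelian pieces.\\
(ii) If $\Prim_eA$ is covered by countably many locally closed metrizable subsets $Y_m\subset\Prim\,A$ with $\dim Y_m\le d$, then $\cdim A\le d$.
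\end{stat}

\begin{proof}
(i) For $b\in A_+$, the irreducible representations in which $b$ has rank one form an abelian piece, namely the spectrum of the abelianization of $\her(b)$. If $a\ge0$ and $\sigma(a)$ is at distance less than $\frac12$ from a rank-one projection, then $\sigma((a-\frac12)_+)$ has rank one. Now let $a$ run through a countable dense subset of $A_+$.

(ii) If $X$ is an abelian piece, each $X\cap Y_m$ is locally closed in $X$, hence $\sigma$-compact, and has dimension at most $d$. Apply the countable sum theorem.
\end{proof}

\pp{4.1.2}
\begin{stat}{Theorem}
For separable $C^*$-algebras $A$ and $B$,
\[
\dr(A\otimes B)\le\dr A+\dr B .
\]
\end{stat}

\begin{proof}
We may assume that $d:=\dr A+\dr B$ is finite. Then $\dr(A\otimes B)$ is finite by the multiplicative estimate of \cite{KW}, 3.3, which also settles the case $d=0$. By Theorem 0.2 it remains to show that $\cdim(A\otimes B)\le d$.

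Since $A$ and $B$ are separable and nuclear, $(\ker\sigma,\ker\sigma')\mapsto\ker(\sigma\otimes\sigma')$ is a homeomorphism from $\Prim\,A\times\Prim\,B$ onto $\Prim(A\otimes B)$ (\cite{RW}, Appendix B). Suppose that $\ker(\sigma\otimes\sigma')\in\Prim_e(A\otimes B)$. All irreducible representations with this kernel are equivalent, so $\sigma(A)\otimes\sigma'(B)$ contains the compact operators. Slicing by vector states, we find nonzero compact operators in $\sigma(A)$ and in $\sigma'(B)$. Hence
\[
\Prim_e(A\otimes B)\subset\Prim_eA\times\Prim_eB .
\]
By 4.1.1(i), the right hand side is a countable union of products $X\times Y$ of nonempty abelian pieces. These satisfy $\dim(X\times Y)\le\dim X+\dim Y\le d$ (\cite{HW}, Theorem III.4), so 4.1.1(ii) applies.
\end{proof}

\medskip\noindent
{\bf Remark:} The homogeneous rank is dominated by the decomposition rank (\cite{KW}, 3.2). So the estimate $\hr(A\otimes B)\le\hr A+\hr B$ of \cite{Wi2}, 3.1.4, holds whenever the two ranks agree on $A$ and on $B$. We make no claim on the homogeneous rank beyond this.

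\pp{4.1.3}
\begin{stat}{Corollary}
Let $A$ be separable with $\dr A<\infty$.\\
(i) For every ideal $I\lhd A$ we have $\dr A=\max\{\dr I,\dr A/I\}$, and likewise for the nuclear dimension.\\
(ii) If $A$ has real rank zero, or if it has no elementary subquotients, then $\dr A\le1$.
\end{stat}

\begin{proof}
(i) The decomposition rank passes to ideals and quotients. If $I$ and $A/I$ are $AF$, so is $A$ (\cite{Br}). Otherwise combine 0.2 and 3.3.2.

(ii) Real rank zero passes to hereditary subalgebras of quotients, so it forces $\cdim A\le0$. In the second case $\cdim A=-1$.
\end{proof}

\subsection{\sc Nilpotent groups}

\pp{4.2.1}
\begin{stat}{Theorem}
Let $G$ be a finitely generated nilpotent group and let $b$ be the rank of $G/[G,G]$. Then $\dr C^*(G)=\dimnuc C^*(G)=b$.
\end{stat}

\begin{proof}
If $b=0$, then $G$ is finite, so let $b\ge1$. The decomposition rank is finite by \cite{EGM}, Theorem 6.4. The compact Lie group $\Gamma:=\mathrm{Hom}(G,\T)$ has dimension $b$, and $\Ch(\Gamma)$ is a quotient of $C^*(G)$. By 0.2 it remains to show that $\cdim C^*(G)\le b$.

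All primitive ideals of $C^*(G)$ are maximal (\cite{MR}). So $\Prim_eC^*(G)$ consists of the finite-dimensional irreducible representations $\sigma:G\to U(k)$. The closure of $\sigma(G)$ is a compact nilpotent Lie group. Its identity component is a torus, on which each group element acts unipotently and with finite order, hence trivially. This torus therefore consists of scalars, and the image of $G$ in $PU(k)$ is finite.

Up to conjugacy there are only countably many homomorphisms $G\to PU(k)$ with finite image, and two lifts of the same one differ by an element of $\Gamma$. So $\Prim_eC^*(G)$ is a countable union of $\Gamma$-orbits. The $k$-dimensional irreducible representations form a locally closed Hausdorff subset of the primitive ideal space. Hence each orbit is locally closed and is a compact manifold of dimension at most $b$. Now apply 4.1.1(ii).
\end{proof}

\pp{4.2.2}
{\bf Examples:} (i) For the group of upper unitriangular integer $m\times m$ matrices both invariants equal $m-1$, whereas the Hirsch length is $m(m-1)/2$. In particular, the $C^*$-algebra of the discrete Heisenberg group has decomposition rank $2$.\\
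(ii) The finiteness hypothesis in 0.2 and 4.1.3 cannot be dropped. The Toeplitz algebra is an extension of $\Ch(\T)$ by the compact operators, but it is not quasidiagonal, so its decomposition rank is infinite.

\end{document}
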